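# Cutting-Plane Mechanisms: Constant-Factor Optimal Noise for Every Linear Query in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study optimal noise for differentially private linear queries when the geometry of the queries is unrelated to that of the cost. We give a polynomial-time mechanism whose mean squared error on large datasets is within a universal constant factor of the best achievable by any mechanism. This holds for every workload of $d$ queries, every $\varepsilon\in(0,1]$ and every $\delta\in[0,1/2]$. The best previous ratios were $O(\log^2 d)$ for pure privacy and $O(\log(1/\delta))$ for approximate privacy. The same guarantee holds for the largest per-query mean squared error. For the expected maximum error we obtain the ratio $O(\log\log d+\sqrt{(\varepsilon+\delta)\log d})$. The noise is built by alternately adding a sensitivity polytope to a convex body and cutting the body at random. The analysis compares the volume of this body with the Shannon capacity, on the same body, of an unknown optimal mechanism.

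## I. Introduction

Differential privacy (DP) [1] limits what the output of an algorithm can reveal about any one record of its input. One of its basic tasks is the release of linear queries. A dataset is a histogram $x\in\mathbb Z_{\ge0}^N$, a workload is a matrix $A\in\mathbb R^{d\times N}$ with columns $a_1,\dots,a_N$, and the goal is to publish an approximation of $Ax$. The usual approach is an *additive* mechanism
$$M(x)=Ax+X,$$
in which the noise $X$ must hide a shift by any column of $A$.

This leads to the following design problem: *given a workload and a cost, can one efficiently construct a private mechanism whose cost is as small as that of any other, up to a constant factor?*

When the cost is measured in the norm that defines the sensitivity, the best additive mechanism for pure DP is known exactly. It is a staircase mechanism, as shown in dimensions one and two by Geng, Kairouz, Oh, and Viswanath [2], [3], and in every dimension by Kulesza, Suresh, and Wang [4]. Melbourne, Diaz, and Asoodeh [5] proved this for every increasing function of the norm, and left open the case of mismatched geometries. Mismatch is the typical situation. The workload dictates the sensitivity polytope $\operatorname{conv}\{\pm a_j\}$, while the cost is usually the mean squared error.

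For general workloads, the problem has been studied through approximation ratios. Hardt and Talwar [6] gave an efficient pure-DP mechanism with ratio $O(\log^{3/2}d)$ for the expected Euclidean error. They assumed the hyperplane conjecture, which is now a theorem [7]. Bhaskara, Dadush, Krishnaswamy, and Talwar [8] obtained $O(\log^2 d)$ for the mean squared error. Under $(\varepsilon,\delta)$-DP, Nikolov, Talwar, and Zhang [9] obtained $O(\log^2d\,\log(1/\delta))$ and asked for better ratios. Edmonds, Nikolov, and Ullman [10] reduced this to $O(\log(1/\delta))$. That factor is unavoidable for the Gaussian noise they use, as a single counting query shows. We remove the dependence on both $d$ and $\delta$.

**Theorem 1 (Informal).** *For every workload, every $\varepsilon\in(0,1]$ and every $\delta\in[0,1/2]$, there is an unbiased additive $(\varepsilon,\delta)$-DP mechanism, running in polynomial time, whose worst-case mean squared error is at most a universal constant times that of any $(\varepsilon,\delta)$-DP mechanism.*

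The competing mechanism may be biased, non-additive and inefficient. It only needs to be defined on datasets of size $O(N^2/\varepsilon)$.

For a sensitivity body $K$, our noise has density proportional to $e^{-d_K(z,U)}$, where $d_K(z,U)$ is the distance in the $K$-norm from $z$ to a convex *seed* $U$. The seed $\{0\}$ gives the $K$-norm mechanism of [6]. Dilates of $K$ give the staircase mechanisms, once the distance is rounded up. A good seed has small variance, and its volume grows by only a constant factor when $K$ is added to it.

We find a seed in $O(d\log d)$ rounds. Each round adds a multiple of $K$ to the current body, chooses a direction with probability proportional to its variance, and keeps one of two well-separated ends at random. A cut loses only a constant factor of volume, so the volume must grow slowly in most rounds.

To bound the variance, we regard the noise of an optimal mechanism as a communication channel whose inputs are the points of the current body. Privacy implies that adding $K$ barely raises the capacity of this channel (Lemma 1). Accuracy implies that cutting a body of large variance lowers the capacity by a constant (Lemma 2). Capacity is nonnegative, so the variance is small in most rounds. The algorithm never computes the capacity or a lower bound on the optimum.

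### A. More Related Work

Nikolov and Tang [11] optimize Gaussian noise for $\ell_p$ errors, with a gap of $\sqrt{\min\{p,\log d\}\log(1/\delta)}$. For the single workload of prefix sums, tight bounds were obtained in 2026 by Bairaktari, Dahl, and Larsen [12] and by Harrison and Leeman [13]. Recent work on the square-root rate for pure DP [14], [15] concerns worst-case workloads on small datasets, which is a different regime.

Several ingredients of our proof come from earlier work. The reduction to additive noise by averaging is due to [8]. The observation that the error covariance of a private mechanism controls the columns of $A$ is from [10]. Sampling-based cutting-plane methods are developed in [16], and potentials involving Minkowski sums appear in contextual search [17]. Balancing expansion against information resembles the data-rate theorems of control theory [18]. We also use multiplicative weights [19] and a variant of the purification technique of [20].

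### B. Paper Organization

Section II contains the model and the background. Section III turns a private mechanism into a channel and gives two rules for its capacity. Section IV presents the algorithm and the main theorems. Section V shows how to sample the noise with the exact privacy guarantee, and Section VI discusses limitations. The remaining proofs are in Appendices A–C.

### C. Notation

Logarithms are natural, $H(p)$ is the binary entropy, and $C$ denotes a universal constant that may change between occurrences. Let $\mathcal H$ be the range of $A$ and $r=\dim\mathcal H$. Convex bodies lie in $\mathcal H$, and $|U|$ denotes $r$-dimensional volume. A symmetric convex body $K$ has norm $\|\cdot\|_K$ and support function $\|p\|_K^*=\max_{u\in K}\langle p,u\rangle$. We write $\partial_b$ for the derivative along a vector $b$.

## II. Basic Definitions and Preliminaries

### A. Differential Privacy

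**Definition 1.** A mechanism $M$ is $(\varepsilon,\delta)$-DP if
$$\Pr(M(x)\in E)\le e^\varepsilon\Pr(M(x')\in E)+\delta$$
for all Borel sets $E$ and all histograms $x,x'$ in its domain with $\|x-x'\|_1=1$.

Throughout, $A\ne0$, $\varepsilon\in(0,1]$ and $\delta\in[0,1/2]$ are rational, and
$$B=\lceil 100N/\varepsilon\rceil,\qquad \bar\delta=\delta+\frac{\varepsilon}{10N},\qquad\kappa=\varepsilon+\bar\delta .$$
Our mechanisms are private on all histograms. Competitors need only be private and accurate on $\mathbb D=\{0,\dots,B\}^N$. We write $\xi_x=M(x)-Ax$ for a competitor's error.

Polynomial time refers to the bit length of $(A,\varepsilon,\delta)$. As usual for continuous mechanisms, we allow exact draws of uniform and Laplace real variables.

### B. Cost Functions

**Assumption 1.** The cost of a second-moment matrix $S\succeq0$ is $F(S)=\max_{Q\in\mathcal Q}\operatorname{tr}(QS)$, where $\mathcal Q$ is a compact set of positive semidefinite matrices. Given $S$, one can find in polynomial time rational vectors $\theta_k$ such that $\sum_k\theta_k\theta_k^\top\preceq Q$ for some $Q\in\mathcal Q$ and $\sum_k\theta_k^\top S\theta_k\ge F(S)/2$.

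Such an $F$ is monotone, convex and positively homogeneous. Examples are the trace (mean squared error), the largest diagonal entry, the largest eigenvalue, and $F_p(S)=\|\operatorname{diag}S\|_{p/2}$ for $p\ge2$.

**Definition 2.** For $a>0$, a mechanism is *$(F,a)$-accurate* if for every $x\in\mathbb D$ there is a bounded Borel set $E_x$ with
$$\Pr(\xi_x\in E_x)\ge0.99,\qquad F\big(\mathbb E[\xi_x\xi_x^\top\mathbf 1_{E_x}(\xi_x)]\big)\le a^2 .$$

This holds if $F(\mathbb E\,\xi_x\xi_x^\top)\le a^2$ for all $x$. If $\mathbb E\|\xi_x\|_p\le a$ for all $x$, where $2\le p\le\infty$, then Markov's inequality shows that the mechanism is $(F_p,100a)$-accurate.

### C. Seeded Noise

Call a rational probability vector $\pi$ on $\{1,\dots,N\}$ *admissible* if $\pi_j\ge1/(2N)$ for all $j$. Define
$$K_\pi=\Big\{Ac:\ \|c\|_1\le\frac2\varepsilon,\ \ |c_j|\le\frac{100\pi_j}{\bar\delta}\ \text{ for all }j\Big\}.\tag{1}$$
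Every such $c$ satisfies $\kappa\|c\|_1\le102$, so
$$K_\pi\subseteq K_*:=(102/\kappa)\operatorname{conv}\{\pm a_j\}.$$
If $\delta\le\varepsilon/N$ and $\pi$ is uniform, then $K_\pi=(2/\varepsilon)\operatorname{conv}\{\pm a_j\}$. A reader interested in pure DP needs only this case.

Let $T=\lceil10d\log(2d)\rceil$, so that $d\log(T+1)\le T/2$.

**Definition 3.** A *seed* for $K$ is a nonempty polytope $U\subseteq7TK$. Its noise density on $\mathcal H$ is
$$g_{K,U}(z)\propto e^{-d_K(z,U)},\qquad d_K(z,U)=\min\{s\ge0:z\in U+sK\}.\tag{2}$$

The function $d_K(\cdot,U)$ is convex and $1$-Lipschitz for $\|\cdot\|_K$. By convexity, a dilation by $2$ about a point of $U$ gives $\int e^{-d_K/2}\le2^r\int e^{-d_K}$. Hence, for every seed and $X\sim g_{K,U}$,
$$\Pr(\|X\|_K>7T+s)\le2^de^{-s/2}.\tag{3}$$

### D. Log-Concave Measures

We use the following known results.

**Proposition 1.**

*(i) [21, Lemmas 5.4 and 5.5] A real log-concave random variable with variance $\sigma^2>0$ has density at most $1/\sigma$. It exceeds its mean with probability at least $1/e$.*

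*(ii) [22] If $X$ is log-concave, $\|\cdot\|$ is a seminorm and $\Pr(\|X\|\le t)\ge c$, then $\Pr(\|X\|>ut)\le(1-c)^{(u+1)/2}$ for $u\ge1$. In particular, $(\mathbb E\|X\|^p)^{1/p}\le C_c\,pt$ for $p\ge1$.*

*(iii) [23]–[25] Suppose polytopes are given as linear images of solution sets of rational inequalities. The uniform distribution on a polytope with nonempty interior in $\mathcal H$, and the density (2), can be sampled within total variation $\tau$ in time polynomial in the description length and $\log(1/\tau)$. If the distribution has mean $z$ and covariance $S$, then polynomially many samples give rational estimates with*
$$0.99\,S\preceq\hat S\preceq1.01\,S,\qquad(\hat z-z)(\hat z-z)^\top\preceq10^{-4}S,\tag{4}$$
*except with any prescribed inverse-polynomial probability.*

The sampler in (iii) is hit-and-run after rounding by the ellipsoid method. Its oracle calls are linear programs.

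## III. From Differential Privacy to Channel Capacity

A private mechanism on integer histograms need not have a density. We first replace it by smooth additive noise.

**Definition 4.** A *reference noise* $W$ is the sum of a bounded random vector in $\mathbb R^d$ and an independent nondegenerate Gaussian vector. If $f$ is its density, we set
$$J_K(W)=\int_{\mathbb R^d}\|\nabla f(z)\|_K^*\,dz .$$
We call $W$ *$\Gamma$-concentrated* if $\Pr(\langle\theta,W\rangle^2>\theta^\top\Gamma\theta)\le1/10$ for every $\theta$.

Note that $J_{sK}(\lambda W)=(s/\lambda)J_K(W)$ for $s,\lambda>0$.

**Theorem 2.** *Suppose some $(\varepsilon,\delta)$-DP mechanism on $\mathbb D$ is $(F,a)$-accurate.*

*(i) We have $F(uu^\top)\le Ca^2$ for every $u\in K_*$.*

*(ii) There is a $\Gamma$-concentrated reference noise $W$ with $F(\Gamma)\le Ca^2$ and $J_{7K_\pi}(W)\le1/100$ for every admissible $\pi$.*

*Suppose instead that the mechanism satisfies $\mathbb E\|\xi_x\|_\infty\le a$ on $\mathbb D$.*

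*(iii) There is a reference noise $W$ with $J_{7K_\pi}(W)\le1/100$ for every admissible $\pi$. Its bounded part has $\ell_\infty$ norm at most $Ca$, and its Gaussian part is centered with coordinate variances at most $C\kappa a^2$.*

The proof is in Appendix A. The following potential appears only in the analysis.

**Definition 5.** For a reference noise $W$ and a nonempty bounded set $U$, let
$$\Psi(U)=\sup I(X;X+W).$$
Here $I$ is mutual information, and the supremum is over finitely supported $X\in U$ independent of $W$.

The function $\Psi$ is nonnegative and monotone under inclusion, and $\Psi(\{0\})=0$. It obeys two rules, proved in Appendix B.

**Lemma 1 (Growth).** *For every symmetric convex body $K$, we have $\Psi(U+K)\le\Psi(U)+J_K(W)$.*

**Lemma 2 (Cut).** *Let $U^+,U^-\subseteq V$ be nonempty. Suppose that $\langle\theta,y^+-y^-\rangle\ge2w>0$ for all $y^\pm\in U^\pm$, and that $\Pr(|\langle\theta,W\rangle|\ge w)\le q\le1/2$. Then, for $p\in(0,1)$,*
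$$p\,\Psi(U^+)+(1-p)\,\Psi(U^-)\le\Psi(V)-H(p)+H(q).$$

## IV. Optimality of the Cutting-Plane Mechanism

The algorithm below does not see the dataset.

**Algorithm 1 (Search for a seed).** The input is a symmetric polytope $K$ spanning $\mathcal H$ and a cost $F$. Set $U_0=\{0\}$. For $t=1,\dots,T$:

1. Set $V_t=U_{t-1}+7K$.
2. Compute estimates $\hat z,\hat S$ of the mean $z_t$ and covariance $S_t$ of the uniform distribution on $V_t$.
3. Apply Assumption 1 to $\hat S$. Choose $\theta=\theta_k$ with probability proportional to $\theta_k^\top\hat S\theta_k$. If all these numbers vanish, set $U_t=V_t$ and skip step 4.
4. Let $\hat\sigma^2=\theta^\top\hat S\theta$, and take a rational $w\in[\hat\sigma/11,\hat\sigma/10]$. Choose a sign uniformly at random and set
$$U_t=\{y\in V_t:\ \pm\langle\theta,y-\hat z\rangle\ge w\}.$$

A run is discarded if some $U_t$ has empty interior. For $K=K_\pi$, each $V_t$ is a linear image of a polytope with $O(tN)$ variables and constraints. It contains a translate of $7K$ and lies in $7tK$. Thus a fixed polynomial precision suffices for all estimates, and the algorithm runs in polynomial time.

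The next lemma, proved in Appendix B, contains the volume estimates.

**Lemma 3.** *Let $U_0=\{0\}$, and let $U_t\subseteq V_t=U_{t-1}+7K$ be convex bodies for $1\le t\le T$. Put*
$$c_t=\log\frac{|V_t|}{|U_t|},\qquad\gamma_t=\log\frac{|U_t+7K|}{|U_t|}\ge0 .$$

*(i) We have $\sum_t\gamma_t\le T/2+\sum_tc_t$.*

*(ii) Suppose $\gamma_t\le6$, and at least half the volume of $U_t$ satisfies $\|y-z\|\le D$, for some point $z$ and seminorm $\|\cdot\|$. Then $X\sim g_{K,U_t}$ satisfies $\mathbb E\|X-z\|^2\le CD^2$.*

**Theorem 3.** *Suppose there is a $\Gamma$-concentrated reference noise $W$ with $J_{7K}(W)\le1/100$. With probability at least $1/2$, one of the seeds $U_t$ of Algorithm 1 satisfies*
$$F(\operatorname{Cov}g_{K,U_t})\le C\,F(\Gamma).$$

*Proof.* Take enough samples that all estimates satisfy (4) with probability at least $0.99$. For the analysis, replace any estimate that violates (4) by one that satisfies it. This changes the run with probability at most $0.01$.

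*Volume.* Let $\sigma^2=\theta^\top S_t\theta$. Each of the two thresholds in step 4 lies within $0.111\sigma$ of $\langle\theta,z_t\rangle$. By Proposition 1(i),
$$|U_t|/|V_t|\ge1/e-0.111>1/4.$$
Lemma 3(i) gives $\sum_t\gamma_t<2T$. Hence fewer than $T/3$ rounds have $\gamma_t>6$.

*Capacity.* Call round $t$ *large* if $F(S_t)>500F(\Gamma)$. Call $\theta_k$ *resolved* if $\theta_k^\top\hat S\theta_k>121\,\theta_k^\top\Gamma\theta_k$. In a large round, the probability of choosing an unresolved vector is at most
$$\frac{121\sum_k\theta_k^\top\Gamma\theta_k}{\sum_k\theta_k^\top\hat S\theta_k}\le\frac{242\,F(\Gamma)}{0.99\,F(S_t)}<\frac12 .$$

For a resolved vector we have $w^2>\theta^\top\Gamma\theta$, so $\Pr(|\langle\theta,W\rangle|\ge w)\le1/10$. Apply Lemma 2 to the two possible outcomes of step 4, with $p=1/2$ and $q=1/10$. In expectation over the sign, the cut lowers $\Psi$ by at least $\log2-H(1/10)>1/3$.

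No cut raises $\Psi$, and by Lemma 1 step 1 raises it by at most $1/100$. If $L$ is the number of large rounds, it follows that
$$0\le\mathbb E\,\Psi(U_T)\le\frac T{100}-\frac{\mathbb EL}6 .$$
By Markov's inequality, $L<T/2$ with probability at least $0.88$.

*Conclusion.* On this event, some round $t$ is not large and has $\gamma_t\le6$. Fix any $\theta$. By Chebyshev's inequality, the points with $|\langle\theta,y-z_t\rangle|>3(\theta^\top S_t\theta)^{1/2}$ occupy at most $1/9$ of $V_t$, and hence at most $4/9$ of $U_t$. Lemma 3(ii), applied to the seminorm $|\langle\theta,\cdot\rangle|$ for every $\theta$, gives
$$\operatorname{Cov}g_{K,U_t}\preceq CS_t .$$
The claim follows from $F(S_t)\le500F(\Gamma)$. ∎

It remains to turn seeds into a mechanism. The following statement, proved in Section V, holds regardless of the quality of the seeds.

**Proposition 2.** *Let $\mathcal S$ be a randomized polynomial-time procedure that maps an admissible $\pi$ to a seed for $K_\pi$. There is a polynomial-time algorithm that calls $\mathcal S$ at most $m=\lceil2N\log(2N)\rceil$ times and outputs a symmetric random vector $X$ with the following properties.*

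*(i) The mechanism $x\mapsto Ax+X$ is $(\varepsilon,\delta)$-DP.*

*(ii) One can write $X=X^\circ+Z$ with $\mathbb E\|Z\|_{K_*}^2\le C$. Given the calls, $X^\circ$ is the difference of two independent samples from $g_{K_\pi,U}$, for a uniformly chosen call $(\pi,U)$.*

We now state the main result.

**Theorem 4.** *There is a polynomial-time algorithm that, given $A$, $\varepsilon\in(0,1]$, $\delta\in[0,1/2]$ and a cost $F$ satisfying Assumption 1, samples a symmetric random vector $X$ such that $x\mapsto Ax+X$ is $(\varepsilon,\delta)$-DP. Whenever some $(\varepsilon,\delta)$-DP mechanism on $\mathbb D$ is $(F,a)$-accurate,*
$$F(\mathbb E\,XX^\top)\le Ca^2 ,$$
*where $C$ is a universal constant.*

*Proof.* Define $\mathcal S$ as follows. Run Algorithm 1 on $K_\pi$ independently $O(\log(mT))$ times. The candidates are the resulting seeds together with $\{0\}$. Estimate $F(\operatorname{Cov}g_{K_\pi,U})$ for every candidate within a constant factor, using (4) and Assumption 1. Return the candidate with the smallest estimate.

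By Theorems 2(ii) and 3, for every admissible $\pi$ the returned seed satisfies
$$F(\operatorname{Cov}g_{K_\pi,U})\le Ca^2$$
except with probability $1/(mT^2)$. By (3) and Theorem 2(i), every seed satisfies the weaker bound $CT^2a^2$.

Apply Proposition 2, and let $g_i$ be the density from the $i$-th call. A union bound over the calls gives
$$\mathbb E\max_iF(\operatorname{Cov}g_i)\le Ca^2.\tag{5}$$
Convexity of $F$ yields $F(\mathbb E\,X^\circ X^{\circ\top})\le Ca^2$. Theorem 2(i) yields
$$F(\mathbb E\,ZZ^\top)\le Ca^2\,\mathbb E\|Z\|_{K_*}^2\le Ca^2.$$
Finally, $XX^\top\preceq2X^\circ X^{\circ\top}+2ZZ^\top$. ∎

**Corollary 1.** *With infima over all $(\varepsilon,\delta)$-DP mechanisms on $\mathbb D$, the noise of Theorem 4 satisfies*
$$F(\mathbb E\,XX^\top)\le C\inf_M\max_{x\in\mathbb D}F(\mathbb E\,\xi_x\xi_x^\top).$$
*If it is run with $F=F_p$, where $2\le p<\infty$, then*
$$\mathbb E\|X\|_p\le Cp\,\inf_M\max_{x\in\mathbb D}\mathbb E\|\xi_x\|_p .$$

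*Proof.* The first claim follows from the remark after Definition 2. For the second, apply Proposition 1(ii) to each coordinate of a centered log-concave vector $Y$. This gives $\mathbb E\|Y\|_p\le Cp\,F_p(\operatorname{Cov}Y)^{1/2}$. Given the chosen call, $X^\circ$ is such a vector, so (5) bounds $\mathbb E\|X^\circ\|_p$. Since $F_p(uu^\top)=\|u\|_p^2$, Theorem 2(i) bounds $\mathbb E\|Z\|_p$. ∎

The case $p=2$, $\delta=0$ is the problem of Hardt and Talwar. For the maximum error we use asymmetric cuts in the tails, which are analyzed in Appendix C.

**Theorem 5.** *For every $A$, $\varepsilon\in(0,1]$ and $\delta\in[0,1/2]$, there is a polynomial-time unbiased additive $(\varepsilon,\delta)$-DP mechanism whose noise satisfies*
$$\mathbb E\|X\|_\infty\le C\Big(\log\log(16d)+\sqrt{(\varepsilon+\delta)\log(16d)}\Big)\inf_M\max_{x\in\mathbb D}\mathbb E\|\xi_x\|_\infty .$$

This ratio is always $O(\sqrt{\log d})$, uniformly in $\delta$. It is $O(\log\log d)$ when $\varepsilon+\delta\le1/\log d$.

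## V. Sampling and Exact Privacy

This section proves Proposition 2.

### A. Sampling from a Seed

Let $\tau>0$ be a precision parameter and $R=\lceil7T+2d+2\log(1/\tau)\rceil$. Sample $g=g_{K,U}$ within total variation $\tau$, and replace the sample by $0$ if its $K$-norm exceeds $R$. By (3), the resulting law $\hat g$ is within $2\tau$ of $g$.

Let $\hat X$ be the difference of two independent samples from $\hat g$. Couple it with the difference $X^\circ$ of two samples from $g$, so that they disagree with probability at most $4\tau$. By (3) and the Cauchy–Schwarz inequality,
$$\mathbb E\|\hat X-X^\circ\|_K^2\le C\sqrt\tau\,R^2.$$
We always take $\tau$ small enough that $\sqrt\tau R^2\le1$.

For $b\in\mathcal H$, define
$$D_g(b)=\int_{\mathcal H}\big(g(z)-e^{\varepsilon/2}g(z+b)\big)_+\,dz .$$
Noise with density $g$ is $(\varepsilon/2,\delta')$-DP if $D_g(\pm a_j)\le\delta'$ for all $j$. Replacing $g$ by $\hat g$ adds at most $2(1+e^{1/2})\tau\le6\tau$ to $\delta'$. Subtracting the second sample is post-processing.

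### B. The Case $\delta\le\varepsilon/N$

We construct a pure $\varepsilon$-DP mechanism. Call $\mathcal S$ once with uniform $\pi$, so that $K=(2/\varepsilon)\operatorname{conv}\{\pm a_j\}$. Every $b\in\operatorname{conv}\{\pm a_j\}$ has $\|b\|_K\le\varepsilon/2$, and hence $D_g(b)=0$. Only the sampling error remains to be removed.

Use $r$ linearly independent vectors $(2/\varepsilon)a_j$ as a basis of $\mathcal H$. In these coordinates,
$$\|z\|_K\le\|z\|_1\le\rho\|z\|_K,$$
where $\log\rho$ is polynomially bounded. Let $\lambda_s(z)=(2s)^{-r}e^{-\|z\|_1/s}$, and put $s=3\rho R$ and $\beta=(rs)^{-2}$. Let $P$ be the law of $\hat X$. We output noise with density
$$f=(1-\beta)\,P*\lambda_{1/r}+\beta\lambda_s .$$
This noise is symmetric, and it can be coupled with $\hat X$ at mean squared $K$-distance at most $C$.

Fix $b\in\operatorname{conv}\{\pm a_j\}$. The law of $\hat X+b$ is at most $e^{\varepsilon/2}P+\nu$, for a measure $\nu$ of mass at most $6\tau$ supported on $\{\|y\|_1\le s\}$. For such $y$ we have $\lambda_{1/r}(z-y)\le e(rs)^r\lambda_s(z)$. Also $\lambda_s(z-b)\le e^{\varepsilon/2}\lambda_s(z)$. Therefore
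$$f(z-b)\le e^{\varepsilon/2}f(z)+6e\tau(rs)^r\lambda_s(z).$$
Since $f\ge\beta\lambda_s$, the right side is at most $e^\varepsilon f(z)$ as soon as
$$6e\tau(rs)^{r+2}\le\varepsilon/2 .$$
The quantity $s$ grows only logarithmically in $1/\tau$, so this holds with $\log(1/\tau)$ polynomially bounded.

### C. The Case $\delta>\varepsilon/N$

Here $\bar\delta\le1.1\delta$. We first show that a seed for $K=K_\pi$ protects the columns on $\pi$-average. Let $g=g_{K,U}$ and $v=d_K(\cdot,U)$, and put
$$\ell_j=\frac{50}{\bar\delta}\big(D_g(a_j)+D_g(-a_j)\big).$$

Suppose $\|p\|_K^*\le1$. Set $c_j=\operatorname{sign}(\langle p,a_j\rangle)\,100\pi_j/\bar\delta$ if $|\langle p,a_j\rangle|>\varepsilon/2$, and $c_j=0$ otherwise. If $\|c\|_1>2/\varepsilon$, rescaling $c$ to have $\ell_1$ norm $2/\varepsilon$ would give a point $u\in K$ with $\langle p,u\rangle>1$. Hence $Ac\in K$, and
$$\sum_j\pi_j\big(|\langle p,a_j\rangle|-\varepsilon/2\big)_+\le\bar\delta/100 .\tag{6}$$
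This applies to $p=\nabla v(z)$ for almost every $z$.

Differentiating $t\mapsto e^{t\varepsilon/2}g(z+tb)$ on $[0,1]$ gives
$$D_g(b)\le e^{1/2}\,\mathbb E_g(\partial_bv-\varepsilon/2)_+ .$$
Together with (6), this shows that $\sum_j\pi_j\ell_j\le1$.

The numbers $\ell_j$ can be estimated by sampling. For $b=\pm a_j$, the quantity $D_g(b)$ is the mean under $g$ of
$$\big(1-e^{\varepsilon/2+v(z)-v(z+b)}\big)_+\le(\|a_j\|_K-\varepsilon/2)_+\le\frac{\bar\delta}{100\pi_j}\le\frac{N\bar\delta}{50}.$$
Thus $\ell_j$ is the mean of a variable in $[0,2N]$. Take $\tau\le\min\{\delta/12,1/(16N)\}$. By Hoeffding's inequality, $O(N^2\log(Nm/\delta))$ samples from $\hat g$ give estimates $\hat\ell_j\in[0,2N]$ with $|\hat\ell_j-\ell_j|\le1$ for all $j$, except with probability $\delta/(4m)$.

Now start with weights $\omega_j=1$ and repeat the following $m$ times. Call $\mathcal S$ with
$$\pi_j=\frac12\Big(\frac{\omega_j}{\|\omega\|_1}+\frac1N\Big),$$
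estimate the $\ell_j$, and multiply each $\omega_j$ by $1+\hat\ell_j/(2N)$.

Suppose all estimates succeed. In each iteration $\sum_j\omega_j\hat\ell_j\le3\|\omega\|_1$, so at the end $\|\omega\|_1\le Ne^{3m/(2N)}$. Since $1+y\ge2^y$ on $[0,1]$, each $j$ satisfies
$$\sum_{i=1}^m\hat\ell_j^{(i)}\le\frac{2N\log N+3m}{\log2}\le6m .$$
Hence the average of $\ell_j$ over the calls is at most $7$.

Choose a call uniformly and output its $\hat X$. Even if the chosen call is revealed, the resulting mechanism is $(\varepsilon/2,\,7\bar\delta/50+6\tau)$-DP. Adding the probability $\delta/4$ of a failed estimate leaves the second parameter below $\delta$. Since $K_\pi\subseteq K_*$, the coupling bounds above give Proposition 2(ii) in both cases. ∎

## VI. Discussion and Limitations

Theorem 4 shows that, on large datasets, the mean squared error of private linear queries can be approximated within a constant factor, by one efficient construction that covers both pure and approximate privacy. For $\delta=0$, the mechanism hides every shift in $\operatorname{conv}\{\pm a_j\}$, so it is also valid in the continuous models of [5], [6].

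In that case the algorithm needs only a linear description of this polytope. It therefore runs in polynomial time for the cube with Euclidean cost, which is the example of mismatch raised in [5].

The constants and the degree of the running time are large, and we have not optimized or implemented the algorithm. Unlike [2]–[5], we do not identify an exact optimum, and we do not treat $\varepsilon>1$. The comparison is with mechanisms that are accurate on datasets of up to $NB$ records. On much smaller datasets, non-additive mechanisms can do better [9]. Finally, we do not obtain a constant ratio for the expected maximum error or for arbitrary norms, and we leave both problems open.

## Appendix A: Proof of Theorem 2

### A. Reduction to Additive Noise

Let $x$ be uniform on $\{0,\dots,B-1\}^N$, and put $Y_0=M(x)-Ax$. The vector
$$Y_j=M(x+e_j)-A(x+e_j)$$
is within total variation $1/B$ of $Y_0$. By privacy, $Y_j+a_j=M(x+e_j)-Ax$ and $Y_0$ satisfy the $(\varepsilon,\delta)$ inequality in both directions.

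Obtain a bounded vector $Y$ by setting $Y_0$ to zero outside a ball that contains it with probability at least $1-1/B$. Let $\mu$ be the law of $Y$ and $\mu^b$ the law of $Y+b$. The total variation errors add at most $(2e+1)/B$ to $\delta$. Hence, for $b=\pm a_j$,
$$\mu^b\le e^\varepsilon\mu+\nu_b,\qquad\nu_b\ge0,\qquad\nu_b(\mathbb R^d)\le\bar\delta .\tag{7}$$

Let $\Sigma=\mathbb E[Y_0Y_0^\top\mathbf 1_{E_x}(Y_0)]$, where the expectation includes $x$. Convexity gives $F(\Sigma)\le a^2$. Markov's inequality gives
$$\Pr\big(|\langle\theta,Y\rangle|>10\sqrt{\theta^\top\Sigma\theta}\,\big)\le0.02\qquad\text{for all }\theta.\tag{8}$$

Let $k=\max\{1,\lfloor1/(4\kappa)\rfloor\}$, so that $k\ge1/(8\kappa)$. Suppose that $k|\langle\theta,a_j\rangle|>20\sqrt{\theta^\top\Sigma\theta}$. By (8), the slab $\{|\langle\theta,\cdot\rangle|\le10\sqrt{\theta^\top\Sigma\theta}\}$ contains $Y$ with probability at least $0.98$, and contains $Y+ka_j$ with probability at most $0.02$. Iterating (7) yields
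$$0.98\le0.02\,e^{k\varepsilon}+k\bar\delta e^{(k-1)\varepsilon}.$$
This is false when $k=1$, because $\bar\delta\le0.6$. It is false when $k>1$, because then $k\kappa\le1/4$. We conclude that
$$a_ja_j^\top\preceq160^2\kappa^2\,\Sigma .\tag{9}$$
Since $u\mapsto F(uu^\top)^{1/2}$ is a seminorm, this proves (i).

### B. Gaussian Smoothing

Let $\Lambda=160^2\kappa\Sigma+\eta I$, where $\eta>0$ satisfies $\eta F(I)\le\kappa a^2$. Then $F(\Lambda)\le C\kappa a^2$, and (9) gives $a_j^\top\Lambda^{-1}a_j\le\kappa$. Let $G\sim\mathcal N(0,\Lambda)$, with density $\varphi$.

**Lemma 4.** *Let $\chi:\mathbb R^d\to[0,1]$ be continuous, with $|\chi(y\pm a_j)-\chi(y)|\le L\kappa$ for all $y$ and $j$. Put $f_\chi=(\chi\mu)*\varphi$. Then, for every admissible $\pi$,*
$$\int\|\nabla f_\chi\|_{K_\pi}^*\le306(1+L)+200 .$$

*Proof.* Let $b=\pm a_j$ and $f=\mu*\varphi$, so that $f_\chi\le f$. By (7),
$$(\chi\mu)^b\le e^\varepsilon\chi\mu+3L\kappa\mu+\nu_b .$$
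Convolving with $\varphi$ gives
$$f_\chi(z-b)\le e^\varepsilon f_\chi(z)+3L\kappa f(z)+(\nu_b*\varphi)(z).$$

For a bound in the other direction, the inequality $e^t\ge1+t$ gives
$$\varphi(y-b)=\varphi(y)\,e^{\langle\Lambda^{-1}b,\,y\rangle-b^\top\Lambda^{-1}b/2}\ge(1-\kappa/2)\varphi(y)-\partial_b\varphi(y).$$
Convolving with $\chi\mu$ gives
$$f_\chi(z-b)\ge(1-\kappa/2)f_\chi(z)-\partial_bf_\chi(z).$$

Combine the two bounds, use $e^\varepsilon-1\le2\kappa$, and take both signs of $b$. This gives
$$|\partial_{a_j}f_\chi|\le3(1+L)\kappa f+(\nu_{a_j}+\nu_{-a_j})*\varphi .$$
By (1) and the bound $\kappa\|c\|_1\le102$,
$$\|\nabla f_\chi\|_{K_\pi}^*\le306(1+L)f+\sum_j\frac{100\pi_j}{\bar\delta}(\nu_{a_j}+\nu_{-a_j})*\varphi .$$
Integrating proves the lemma. ∎

To prove (ii), take $\chi=1$. Lemma 4 gives $J_{K_\pi}(Y+G)\le506$. By (8) and the Gaussian tail bound at two standard deviations, $Y+G$ is $(200\Sigma+8\Lambda)$-concentrated. Take $W=C_1(Y+G)$ for a sufficiently large universal constant $C_1$.

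To prove (iii), run the construction with $F=F_\infty$, with $100a$ in place of $a$, and with $E_x=\{\|y\|_\infty\le100a\}$. Take
$$\chi(y)=\min\big\{1,\ (2-\|y\|_\infty/(100a))_+\big\}.$$
By (9), the hypothesis of Lemma 4 holds with $L=160$. Moreover, $\int\chi\,d\mu\ge0.99$. Let $Y'$ have law proportional to $\chi\mu$, so that $\|Y'\|_\infty\le200a$. Then $J_{K_\pi}(Y'+G)\le C$, and a constant multiple of $Y'+G$ is the required noise. ∎

## Appendix B: Proofs of Lemmas 1–3

### A. Proof of Lemma 1

Let $X'$ take the values $y_k+u_k$ with probabilities $p_k$, where $y_k\in U$ and $u_k\in K$. Let $X_t$ take the values $y_k+tu_k$ with the same probabilities. If $f$ is the density of $W$, then $X_t+W$ has density
$$q_t=\sum_kp_kf_{k,t},\qquad f_{k,t}(z)=f(z-y_k-tu_k).$$
We have $I(X_t;X_t+W)=h(q_t)-h(f)$, where $h$ is differential entropy.

Each $q_t$ is a Gaussian convolution of a compactly supported measure. Thus $f_{k,t}$ and $\nabla f_{k,t}$ have Gaussian decay, while $\log q_t$ and $\nabla\log q_t$ grow at most quadratically, uniformly in $t\in[0,1]$. We may therefore differentiate under the integral and integrate by parts:
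$$\frac d{dt}h(q_t)=\sum_kp_k\int\langle u_k,\nabla f_{k,t}\rangle\log q_t=-\sum_kp_k\int\frac{f_{k,t}}{q_t}\langle u_k,\nabla q_t\rangle\le\int\|\nabla q_t\|_K^* .$$
By the triangle inequality, the last integral is at most $J_K(W)$. Integrating over $t\in[0,1]$ gives
$$I(X';X'+W)\le\Psi(U)+J_K(W).$$
Take the supremum over $X'$. ∎

### B. Proof of Lemma 2

Take finitely supported $X^\pm\in U^\pm$. Let $\zeta$ be an independent sign that equals $+$ with probability $p$. Put $X=X^\zeta$ and $Z=X+W$. Since $X$ determines $\zeta$,
$$\Psi(V)\ge I(X;Z)=I(\zeta;Z)+p\,I(X^+;X^++W)+(1-p)\,I(X^-;X^-+W).$$
Comparing $\langle\theta,Z\rangle$ with the midpoint of the gap recovers $\zeta$ with error probability at most $q$. Fano's inequality gives $I(\zeta;Z)\ge H(p)-H(q)$. Take suprema over $X^\pm$. ∎

### C. Proof of Lemma 3

Put $V_{T+1}=U_T+7K$. Since $V_1=7K$ and $V_{T+1}\subseteq7(T+1)K$, telescoping gives
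$$\sum_t\gamma_t=\log\frac{|V_{T+1}|}{|V_1|}+\sum_tc_t\le d\log(T+1)+\sum_tc_t .$$
This proves (i).

For (ii), write $U=U_t$. By the Brunn–Minkowski inequality, the increasing function $s\mapsto\log|U+sK|$ is concave. Hence $|U+sK|\le e^{6+6s/7}|U|$ for all $s\ge0$, and
$$\int e^{-d_K(y,U)}\,dy=\int_0^\infty e^{-s}|U+sK|\,ds\le7e^6|U| .$$
The density $g_{K,U}$ is constant on $U$, so $\Pr(\|X-z\|\le D)\ge e^{-6}/14$. Apply Proposition 1(ii) to $X-z$. ∎

## Appendix C: Proof of Theorem 5

Suppose a competitor satisfies $\mathbb E\|\xi_x\|_\infty\le a$ on $\mathbb D$. Let $W$ be the noise of Theorem 2(iii), and fix $K=K_\pi$.

### A. Cuts in the Tails

Put $p_k=16^{-2^k}$, and let $k_*\ge0$ be the least integer with $p_{k_*+1}\le1/(16d)$. Then $1/(16d)\le p_k\le1/16$ for $k\le k_*$.

For a parameter $w>0$, let $w_k=w(1+\sqrt{\kappa2^k})$, rounded up to a rational within a factor of two. Then
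$$\sum_{k\le k_*}w_k\le Cw\Phi,\qquad\Phi:=\log\log(16d)+\sqrt{\kappa\log(16d)} .$$
By the Gaussian tail bound, there is a universal $C_0$ such that $w\ge C_0a$ implies
$$\Pr(|W_i|\ge w_k/2)\le p_k^2\qquad\text{for all }i,k.\tag{10}$$

We keep step 1 of Algorithm 1 and replace steps 2–4 by the following loop on the current body.

1. For each $\theta=\pm e_i$ not orthogonal to $\mathcal H$, and each $k\le k_*+1$, estimate a threshold $q_k$. It should be such that $\{\langle\theta,y\rangle\ge q_k\}$ occupies a fraction in $[p_k/2,2p_k]$ of the body.
2. If $q_{k+1}-q_k\le w_k$ for all $\theta$ and all $k\le k_*$, end the round and call the body $U_t$.
3. Otherwise choose a violating pair $(\theta,k)$. With probability $p_k$, keep the part where $\langle\theta,y\rangle\ge q_{k+1}$. With the remaining probability, keep the part where $\langle\theta,y\rangle\le q_k$. Return to step 1.

The run is discarded if it makes $dT$ cuts in total, or if the body has empty interior.

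All probabilities involved are at least inverse polynomial in $d$, so empirical quantiles provide the thresholds. With valid thresholds, every body has volume at least $e^{-\operatorname{poly}(d)}|K|$, so polynomial precision suffices. As in Theorem 3, we may assume that all estimates are valid, at a cost of $0.01$ in probability.

### B. Capacity and Volume

Assume $w\ge C_0a$, and consider a cut with $p=p_k$. By (10) and Lemma 2, it lowers $\Psi$ in expectation by at least
$$H(p)-H(p^2)\ge\tfrac12p\log(1/p)\ge\frac1{12d}.$$
Here we used $H(p^2)\le3p^2\log(1/p)$ and $p\le1/16$. The expected loss of log-volume is at most
$$p\log(2/p^2)-\log(1-2p)\le4p\log(1/p),$$
which is at most eight times the expected decrease of $\Psi$.

By Lemma 1 and $\Psi\ge0$, the expected total decrease of $\Psi$ is at most $T/100$. Hence the expected total loss of log-volume is at most $0.08T$, and the expected number of cuts is at most $0.12dT$. By Markov's inequality, with probability at least $0.7$ the run is completed and $\sum_tc_t\le T/2$. Lemma 3(i) then gives a round with $\gamma_t\le1$.

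Let $z$ be the mean of the uniform distribution on this $U_t$, and let $\sigma$ be its standard deviation along $\theta=\pm e_i$. The interval $[q_0,q_1)$ has length at most $w_0$ and probability at least $1/32-1/128$. Proposition 1(i) gives $\sigma\le43w_0$. Chebyshev's inequality gives $q_0\le\langle\theta,z\rangle+6\sigma$. Therefore
$$q_{k_*+1}-\langle\theta,z\rangle\le259\sum_{k\le k_*}w_k\le Cw\Phi .$$
By a union bound, the points with $\|y-z\|_\infty>Cw\Phi$ occupy a fraction at most $4d\,p_{k_*+1}\le1/4$ of $U_t$. By Lemma 3(ii), independent samples $X_1,X_2$ from $g_{K,U_t}$ satisfy
$$\mathbb E\|X_1-X_2\|_\infty\le Cw\Phi .$$

### C. Choosing the Scale

Let $\rho_\infty=\max_{u\in K}\|u\|_\infty$. Theorem 2(i), with $F=F_\infty$, gives $\rho_\infty\le Ca$. We try $w=2^i\rho_\infty$ for $0\le i\le\lceil\log_2d\rceil$, and we also include the seed $\{0\}$.

If $C_0a\le d\rho_\infty$, one of these values of $w$ lies in $[C_0a,Ca]$. Otherwise, the seed $\{0\}$ satisfies $\mathbb E\|X_1\|_K=r$, and hence $\mathbb E\|X_1-X_2\|_\infty\le2d\rho_\infty\le2C_0a$.

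Repeat each run $O(\log(mT))$ times. Estimate $\mathbb E\|X_1-X_2\|_\infty$ within a factor of two for every candidate seed. Polynomially many samples suffice, because Proposition 1(ii) bounds the second moment by a constant times the squared mean. Let $\mathcal S$ return the candidate with the smallest estimate.

Except with probability $1/(mT^2)$, the returned seed has $\mathbb E\|X_1-X_2\|_\infty\le Ca\Phi$. By (3), every seed satisfies the bound $CTa$. Proposition 2 and Theorem 2(i) now give an unbiased $(\varepsilon,\delta)$-DP mechanism with $\mathbb E\|X\|_\infty\le Ca\Phi$. Since $\kappa\le1.1(\varepsilon+\delta)$, the theorem follows. ∎
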